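\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\HH}{\mathbb H}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\Cv}{\mathbb C_v}
\newcommand{\G}{\mathbf G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{On volumes and Margulis numbers of hyperbolic orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

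\begin{abstract}
We prove that a hyperbolic $n$--orbifold has volume at least $\exp(-Cn(\log n)^4)$, where $C$ is an absolute constant. Earlier general bounds decay like $\exp(-cn^2\log n)$ or faster. The main step is a Margulis lemma for closed orbifolds whose constant is quasi-polynomial in $1/n$, and polynomial for manifolds.
\end{abstract}

\maketitle

\section{Introduction}

Write $SO_o(n,1)$ for the group of orientation-preserving isometries of hyperbolic space $\HH^n$. Each discrete subgroup $\Gamma$ determines a \emph{hyperbolic $n$--orbifold} $Q=\HH^n/\Gamma$, which is a \emph{manifold} if $\Gamma$ is torsion free. By a theorem of Kazhdan and Margulis \cite{KM}, the volumes of these orbifolds are bounded away from zero in each dimension. Adeboye and Wei \cite{AW} derived an explicit bound from H.~C.~Wang's quantitative form of that theorem \cite{Wang}. Adeboye, M.~Wang and Wei \cite{AWW} sharpened it, and theirs is the best general bound we know of. Both bounds are at most $\exp(-(\frac14-o(1))n^2\log n)$.

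The aim of this paper is to lower the exponent from $n^2\log n$ to almost linear in $n$. Throughout, $C$ denotes a positive absolute constant that may change from one occurrence to the next.

\begin{theorem}\label{main}
For $n\ge2$, every hyperbolic $n$--orbifold $Q$ satisfies
\[\Vol[Q]\ \ge\ \exp\bigl(-Cn(\log n)^4\bigr).\]
If $Q$ is a manifold, or is not compact, then $\Vol[Q]\ge n^{-Cn}$.
\end{theorem}

Call $r>0$ a \emph{Margulis number} of $\Gamma$ if, for every $x\in\HH^n$, the elements that move $x$ by at most $r$ generate a virtually abelian group. The Margulis numbers supplied by known proofs are exponentially small in $n$. Belolipetsky \cite[\S5]{Bel} posed the problem of improving them and suggested that a polynomial bound should hold. Theorem~\ref{main} rests on the following result in that direction.

\begin{theorem}\label{margulis}
Let $\Gamma<SO_o(n,1)$ be a cocompact lattice. Then $\exp(-C(\log n)^4)$ is a Margulis number of $\Gamma$. If $\Gamma$ is torsion free, so is $n^{-C}$.
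\end{theorem}

\begin{remark}
The constant $C$ is not computed, and no numerical improvement is claimed in low dimensions. Theorem~\ref{margulis} is not proved for groups with parabolic elements; cusped orbifolds are handled by a classical horoball argument. The classification of finite simple groups is used once, through Theorem~\ref{collins}, and Theorem~\ref{margulis} does not depend on it.
\end{remark}

The usual proofs of the Margulis lemma apply the pigeonhole principle in the rotation group, at a cost exponential in $n$. We use arithmetic instead. Isometries with small displacement generate a group of slow growth. Slow growth forces small height, and the product formula shows that an element of small height has finite order. Finally, among such elements of finite order we can halve the rank of $g-1$ indefinitely, which is absurd.

The height we use is due to Breuillard \cite{Br}, who proved a gap theorem for it in each fixed dimension and compared that theorem to the Margulis lemma. Arguments over all places were used to bound growth in \cite{EMO,Br2}, and the gap theorem was applied to arithmetic locally symmetric spaces in \cite{FHR}. Chen, Hurtado and Lee \cite{CHL} reproved the gap by applying the product formula to a quantity that is small at archimedean places, as we do in Proposition~\ref{torsion}. They also record Breuillard's question of whether the gap is polynomial in the dimension. What is new here is the control of the dimension, for the groups that arise from closed orbifolds. Other borrowed ideas are credited where they appear.

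Section~\ref{heights} sets up heights, and Section~\ref{discrete} collects what we need about discrete groups. Section~\ref{growth} bounds height by growth, and Section~\ref{gap} bounds height from below. The two theorems are proved in Section~\ref{volumes} and compared with earlier work in Section~\ref{compare}.

\medskip

As in \cite{AW}, a volume bound limits the symmetries of a manifold. Apply Theorem~\ref{main} to $M/H$, and use Mostow--Prasad rigidity for the second assertion below.

\begin{corollary}
Let $M$ be an orientable hyperbolic $n$--manifold of finite volume. A group $H$ of orientation-preserving isometries of $M$ has order at most $\Vol[M]\exp(Cn(\log n)^4)$. For $n\ge3$, the order of $\Out(\pi_1(M))$ is at most twice this number.
\end{corollary}

\section{Heights in $SO_o(N-1,1)$}\label{heights}

We fix a sufficiently large absolute constant $N_0$. In Sections~\ref{heights}, \ref{growth} and~\ref{gap} we assume $N\ge N_0$. Let $V=\Qbar^N$, let $q$ be the standard bilinear form of signature $(N-1,1)$, and let $\G=SO(q)$. This is a connected algebraic group. Its Lie algebra $\mathfrak g$ is simple, and every automorphism of $\mathfrak g$ is conjugation by an element of $O(q)$. Let $W\subset V\otimes V$ be the space of symmetric tensors killed by $q$. The representations $V$ and $W$ are irreducible and not isomorphic.

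\begin{definition}
A set $S\subset SO_o(N-1,1)$ of matrices with algebraic entries is \emph{admissible} if $1\in S=S^{-1}$, $|S|\le N^4$, and the group $\Lambda=\langle S\rangle$ is Zariski dense in $\G$ and has no parabolic elements. Its \emph{growth rate} is $\omega(S)=\lim_k\frac1k\log|S^k|$.
\end{definition}

In particular every element of $\Lambda$ is diagonalizable.

\begin{lemma}\label{escape}
Let $z$ be a vector in a representation of $\Lambda$ of dimension at most $M$. Then $S^Mz$ and $\Lambda z$ have the same span. Hence a matrix coefficient of this representation that vanishes on $S^M$ vanishes on $\Lambda$.
\end{lemma}

\begin{proof}
The spans of the sets $S^kz$ increase strictly until one of them is $\Lambda$--invariant.
\end{proof}

Let $K$ be a number field containing the entries of $S$. For a place $v$ of $K$, let $|\cdot|_v$ extend the standard absolute value of $\mathbb Q$, and let $\Cv$ be the completion of an algebraic closure of $K_v$. Write
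\[\int f=\sum_v\frac{[K_v:\mathbb Q_v]}{[K:\mathbb Q]}f(v).\]
The symbols $\int_\infty$ and $\int_f$ denote the sums over archimedean and finite places. Thus $\int_\infty1=1$, and the product formula reads $\int\log|\mu|_v=0$ for $\mu\ne0$. The Weil height is $\hgt(\mu)=\int\log^+|\mu|_v$.

A \emph{frame} at $v$ is a basis of $\Cv^N$. It defines a norm: the Hermitian norm of the coordinates if $v$ is archimedean, and their maximum if $v$ is finite. Matrices and functionals carry the operator norm, and $\|\cdot\|_2$ is the Hilbert--Schmidt norm. A basis is \emph{orthonormal} if it defines the same norm as the frame. By Gram--Schmidt or Gaussian elimination, every flag has an adapted orthonormal basis. So a functional on a subspace extends with the same norm. Also, a matrix is upper triangular in some orthonormal basis, with its eigenvalues in any prescribed order. Given a frame, put
\[\ell_v(g)=\log\max(\|g\|,\|g^{-1}\|),\qquad b_v=\max_{s\in S}\ell_v(s).\]
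The function $\ell_v$ is nonnegative and subadditive.

\begin{definition}[Breuillard \cite{Br}]
Let $\beta_v$ be the infimum of $b_v$ over all frames at $v$. The \emph{minimal height} of $S$ is $\cH(S)=\int\beta_v$.
\end{definition}

A \emph{system of frames} consists of a frame at each place, equal to the standard basis at almost all places. If $\cH(S)<\eta$, then some system has $\int b_v<\eta$. We enlarge $K$ whenever convenient and pull the frames back to the new places. This changes none of the integrals.

The next lemma is a standard Vandermonde estimate. It takes the place of the equidistribution theorem used in \cite{Br}.

\begin{lemma}\label{vander}
Let $T\ge2$ be an integer and $\mu\in K^\times$.
\begin{enumerate}
\item[(a)] If $\mu^j\ne1$ for $0<j<T$, then
\[\int_\infty\log^+\frac1{T|\mu-1|_v}+\int_f\log^+\frac1{|\mu-1|_v}\le T\hgt(\mu)+\frac{\log T}{T-1}.\]
\item[(b)] If $\mu\neq1$ is a root of unity, then $\int_\infty\log^+\frac1{T|\mu-1|_v}\le\frac{\log T}{T-1}$.
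\end{enumerate}
\end{lemma}

\begin{proof}
The nonzero determinant $\Theta=\prod_{0\le i<j<T}(\mu^j-\mu^i)$ has $B=\binom T2$ factors. Put $M=\max(1,|\mu|_v)$. At an archimedean place each factor is at most $T|\mu-1|_vM^T$, and Hadamard's inequality gives $|\Theta|_v\le T^{T/2}M^{TB}$. Therefore
\[\frac1B\log|\Theta|_v\le T\log M+\frac{\log T}{T-1}-\log^+\frac1{T|\mu-1|_v}.\]
At a finite place each factor is at most $\min(1,|\mu-1|_v)M^T$. The product formula now gives (a). Part (b) follows from (a) if the order of $\mu$ is at least $T$. Otherwise $|\mu-1|_v\ge2\sin(\pi/T)\ge1/T$ at every archimedean place.
\end{proof}

\begin{lemma}\label{proj}
Fix a frame at $v$. Let $g\in SL_N(\Cv)$ and $\ell=\ell_v(g)$. Let $P$ be the spectral projection of $g$ for a set $E$ of eigenvalues. Suppose that $0<\delta\le1$ and that $|\lambda/\lambda'-1|_v\ge\delta$ for all eigenvalues $\lambda\in E$, $\lambda'\notin E$. For a real number $T\ge1$, put
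\[\phi=NT\ell+\log^+\frac1{T\delta}.\]
\begin{enumerate}
\item[(a)] If $v$ is finite, then $\log\|P\|\le N(2\ell+\log(1/\delta))$.
\item[(b)] If $v$ is archimedean, then $P$ is within $e^{N\phi}-1$ of the orthogonal projection onto its range.
\item[(c)] If $v$ is archimedean, $g$ has finite order, and $|\lambda/\lambda'-1|_v\ge\delta$ for all pairs of distinct eigenvalues, then $\ell_v(g^a)\le2N^2\phi$ for every integer $a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Make $g$ upper triangular in an orthonormal basis, with the eigenvalues in $E$ first. In block form,
\[g=\begin{pmatrix}g_1&B\\0&g_2\end{pmatrix},\qquad P=\begin{pmatrix}1&X\\0&0\end{pmatrix},\qquad g_1X-Xg_2=B.\]
Write the operator $X\mapsto g_1X-Xg_2$ as $\mathcal D+\mathcal N$, where $\mathcal D$ comes from the diagonal of $g$. The operator $\mathcal D$ multiplies each entry by a number of absolute value at least $e^{-\ell}\delta$. The operator $\mathcal N$ moves entries strictly up or to the right. Hence
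\[X=\sum_{j=0}^{N-1}(-\mathcal D^{-1}\mathcal N)^j\mathcal D^{-1}B.\]
At a finite place this gives $\|X\|\le(e^{2\ell}/\delta)^N$, which proves (a).

At an archimedean place, let $u$ be the Hilbert--Schmidt norm of the strictly upper triangular part of $g$. As $g^{-1}$ is upper triangular,
\[u\le\|g^*-g^{-1}\|_2\le2\sqrt N\sinh\ell\le2\sqrt N\,\ell e^\ell.\]
The series gives $\|X\|_2\le(1+2ue^\ell/\delta)^N-1$. Part (b) follows, since
\[1+2ue^\ell/\delta\le e^{2\ell}\bigl(1+4\sqrt N\,T\ell\bigr)\max\bigl(1,1/(T\delta)\bigr)\le e^\phi.\]

For (c), list the distinct eigenvalues as $\lambda_1,\lambda_2,\dots$, and let $P_j$ be the spectral projection for the first $j$ of them, with $P_0=0$. Then $g^a=\sum_j\lambda_j^a(P_j-P_{j-1})$. Replacing each $P_j$ by the orthogonal projection onto its range turns this sum into a unitary matrix. By (b) and Bernoulli's inequality, $\|g^a\|\le1+2N(e^{N\phi}-1)\le e^{2N^2\phi}$. The same holds for $-a$.
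\end{proof}

\section{Discrete Subgroups of $SO_o(n,1)$}\label{discrete}

This section reduces Theorem~\ref{main} to Theorem~\ref{margulis}, and Theorem~\ref{margulis} to a statement about admissible sets. We begin with two published results. The first is \cite[Theorem 5.2]{Wang}, whose radius is about $0.228$ in this normalization \cite{AW}.

\begin{theorem}[Wang]\label{wang}
Let $n\ge4$, and give $SO_o(n,1)$ the left invariant metric with $\|X\|^2=\frac12\tr(X^TX)$ on its Lie algebra. Every discrete subgroup has a conjugate with no nontrivial element within distance $1/5$ of the identity.
\end{theorem}

If $\|\gamma-1\|_2\le1/10$, then the path $\exp(t\log\gamma)$, $0\le t\le1$, has length less than $1/5$. So the conjugate in Theorem~\ref{wang} satisfies
\begin{equation}\label{far}
\|\gamma-1\|_2>1/10\quad\text{for all }\gamma\ne1.
\end{equation}

\begin{theorem}[Collins \cite{Col}]\label{collins}
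For $d\ge71$, every finite subgroup of $GL_d(\mathbb C)$ has an abelian normal subgroup of index at most $(d+1)!$.
\end{theorem}

\begin{prop}\label{count}
Let $n\ge70$, and let $r\le1/100$ be a Margulis number of a cocompact lattice $\Gamma<SO_o(n,1)$. Then $\Vol[\HH^n/\Gamma]\ge r^nn^{-Cn}$.
\end{prop}

\begin{proof}
Conjugate $\Gamma$ so that (\ref{far}) holds. Let $o$ be the point fixed by $SO(n)$, and let $\Sigma=\{\gamma\in\Gamma:d(o,\gamma o)\le r\}$. The group $\langle\Sigma\rangle$ is virtually abelian and its elements are diagonalizable. So its Zariski closure $\mathbf H$ in $GL_{n+1}(\mathbb C)$ has a torus $\mathbf T$ as identity component. The group $\mathbf H$ permutes the weights of $\mathbf T$, so the centralizer $\mathbf Z$ of $\mathbf T$ in $\mathbf H$ has index at most $(n+1)!$. Some finite subgroup meets every component of $\mathbf Z$ \cite[Lemme 5.11]{BoS}. Apply Theorem~\ref{collins} to it, and multiply the resulting abelian subgroup by $\mathbf T$. It follows that $\langle\Sigma\rangle$ has a simultaneously diagonalizable subgroup $A$ of index at most $(n+1)!\,(n+2)!$.

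Cut the annulus $\frac12\le|z|\le2$ into $Cn$ pieces so that the ratio of two points of a piece is within $1/(20\sqrt{n+1})$ of $1$. Fix $\gamma_0\in\Sigma$. For $\gamma\in\Sigma\cap\gamma_0A$, record the pieces that contain the $n+1$ diagonal entries of $\gamma_0^{-1}\gamma$. Suppose that $\gamma$ and $\gamma'$ have the same record. Then $g=\gamma^{-1}\gamma'$ moves $o$ by some $d\le2r$, and its eigenvalues satisfy $\sum|\lambda_i-1|^2\le1/400$. We have $\|g\|_2^2=n-1+2\cosh2d$, and $\sum|\lambda_i|^2\ge n+1$ because $\det g=1$. Triangularizing $g$ gives
\[\|g-1\|_2^2=\sum|\lambda_i-1|^2+\|g\|_2^2-\sum|\lambda_i|^2\le\tfrac1{400}+4\sinh^2d<\tfrac1{100}.\]
By (\ref{far}), $\gamma=\gamma'$. Thus $|\Sigma|\le(n+1)!\,(n+2)!\,(Cn)^{n+1}\le n^{Cn}$.

The ball of radius $r/2$ about $o$ has volume at least $(r/\sqrt n)^n$, and it maps to $\HH^n/\Gamma$ at most $|\Sigma|$--to--one.
\end{proof}

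The argument for cusps is classical; compare \cite{Her,Kel98}.

\begin{prop}\label{cusp}
If $\Gamma<SO_o(n,1)$ is a lattice that is not cocompact, then $\Vol[\HH^n/\Gamma]\ge n^{-Cn}$.
\end{prop}

\begin{proof}
Put a cusp at $\infty$ in the upper half-space. Its stabilizer $\Gamma_\infty$ is a crystallographic group of $\mathbb R^{n-1}$. The index of the translation lattice in $\Gamma_\infty$ is the order of a finite subgroup of $GL_{n-1}(\mathbb Z)$, so it is at most $(2n)!$ by Minkowski's bound (see \cite{GL}). Scale so that the shortest translation has length $1$. The lattice then has covolume at least $n^{-n/2}$. By the Shimizu--Leutbecher lemma for pure translations \cite{Her,Wat}, the horoball $\{x_n>1\}$ is disjoint from its images under elements outside $\Gamma_\infty$. Its quotient has volume at least $n^{-n/2}/((n-1)(2n)!)$.
\end{proof}

By the classical Margulis lemma, there is an absolute constant $r_0\le1/100$ that is a Margulis number of every discrete group of isometries of $\HH^m$ with $m<N_0$.

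\begin{prop}\label{reduce}
Let $\Gamma<SO_o(n,1)$ be a cocompact lattice, and suppose that $r\le r_0$ is not a Margulis number of $\Gamma$. Then for some $N$ with $N_0\le N\le n+1$ there is an admissible set $S\subset SO_o(N-1,1)$ with $\omega(S)\le3nr$. If $\Gamma$ is torsion free, so is $\langle S\rangle$.
\end{prop}

\begin{proof}
We have $n\ge N_0$. By local rigidity we may conjugate $\Gamma$ to have algebraic entries \cite[Chapters VI and VII]{Rag}. It has no parabolic elements. Choose $x$ so that the finite set $\Sigma=\{\gamma:d(x,\gamma x)\le r\}$ generates a group that is not virtually abelian, hence non-elementary.

Let $V_0\subset\mathbb R^{n+1}$ be the span of the null lines in the limit set of $\langle\Sigma\rangle$, and let $N=\dim V_0$. The space $V_0$ is invariant and has signature $(N-1,1)$. Attracting fixed points of loxodromic elements are dense in the limit set, so $V_0$ is spanned by real algebraic vectors. Restrict $\langle\Sigma\rangle$ to $V_0$, using a real algebraic basis in which the form is standard. The kernel is finite. The image $\Lambda_1$ is a non-elementary discrete group of isometries of $\HH^{N-1}$, with algebraic entries and no parabolics. Its generators move the nearest point projection $x_1$ of $x$ by at most $r$. Hence $N\ge N_0$.

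A connected Lie subgroup of $SO_o(N-1,1)$ that fixes no point of $\HH^{N-1}\cup\partial\HH^{N-1}$ and preserves no proper totally geodesic subspace is the whole group \cite[\S4.4]{CG}. This applies to the identity component of the real points of the Zariski closure of $\Lambda_1$. Indeed, that component contains a finite index subgroup of $\Lambda_1$, which has the same limit set. So the orientation-preserving subgroup of $\Lambda_1$ is Zariski dense in $\G$. It is generated by the set $S_1$ of its elements that are products of at most three of the generators.

Choose elements of $S_1$ one at a time, each enlarging the subalgebra of $\End V\oplus\End\mathfrak g$ generated so far, for as long as possible. Adjoin their inverses and $1$ to obtain $S$. Then $|S|\le2(N^2+N^4/4)+1\le N^4$, and $\langle S\rangle$ is irreducible on $V$ and on $\mathfrak g$. A finite group fixes a point of $\HH^{N-1}$, so $\langle S\rangle$ is infinite. The Lie algebra of its Zariski closure is therefore a nonzero invariant subspace of $\mathfrak g$, and so equals $\mathfrak g$. Thus $S$ is admissible.

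Elements of $S^k$ move $x_1$ by at most $3rk$. By discreteness, the number of elements moving $x_1$ by at most $R$ is $O(e^{(N-2)R})$ as $R\to\infty$. Hence $\omega(S)\le3nr$. If $\Gamma$ is torsion free, the kernel above is trivial, which gives the last assertion.
\end{proof}

\section{Growth Rate and Minimal Height}\label{growth}

Furstenberg \cite{Fur} showed that an unbounded group preserving a measure on projective space forces that measure onto proper subspaces. The following proof is a quantitative form of his argument, carried out at every place.

\begin{prop}\label{slow}
If $S$ is admissible and $\omega(S)<N^{-20}$, then $\cH(S)\le N^{10}\sqrt{\omega(S)}$.
\end{prop}

\begin{proof}
Fix $\epsilon$ with $\omega(S)<\epsilon\le N^{-20}$. Let $\nu$ be the probability measure on $\Lambda$ proportional to $e^{-\epsilon|\gamma|}$, where $|\gamma|$ is word length. For $g\in\Lambda$ and $E\subset\Lambda$,
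\begin{equation}\label{quasi}
\nu(gE)\ge e^{-\epsilon|g|}\nu(E).
\end{equation}
By Burnside's theorem, the image of $\Lambda$ spans $\End V\oplus\End W$. This algebra has dimension $D\le N^4$. By Lemma~\ref{escape} it has a basis $h_1,\dots,h_D\in S^D$. The determinant $\Delta=\det(\tr_{V\oplus W}(h_ih_j))$ is a nonzero element of $K$.

Fix a place $v$ and a frame, extend scalars to $\Cv$, and put $b=b_v$. Give $V\otimes V$ the product frame and $W$ the induced norm. Let $\iota=\iota_v$ be $1$ if $v$ is archimedean or divides $2$, and $0$ otherwise. Set
\[\kappa=20D^2(b+\iota)-\log|\Delta|_v.\]

\smallskip\noindent\emph{Step 1: norms are controlled by traces.}
The entries of the matrix defining $\Delta$ are at most $D^\iota e^{4Db}$, so all its minors are at most $e^{4D^2(b+\iota)}$. In particular $\kappa\ge16D^2(b+\iota)$. Let $U$ be $V$ or $W$. Expanding $Y\in\End U$ in the basis $h_i$ by Cramer's rule gives
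\begin{equation}\label{cramer}
\|Y\|\le e^\kappa\max_i|\tr_U(Yh_i)|.
\end{equation}
For $Y$ of rank one, this says
\begin{equation}\label{rankone}
\|\theta\|\,\|z\|\le e^\kappa\max_i|\theta(h_iz)|\qquad(z\in U,\ \theta\in U^*).
\end{equation}
Take $U=V$ and $\theta=q(\cdot,z')$, and use $q(h_iz,z')=q(z,h_i^{-1}z')$. Writing $\|q\|$ for the norm of the bilinear form, we get
\begin{equation}\label{form}
\|q\|\,\|z\|\le e^{2\kappa}\|q(z,\cdot)\|.
\end{equation}

\smallskip\noindent\emph{Step 2: avoiding two hyperplanes.}
Let $\alpha,\alpha'\in V^*$ have norm one. We claim that for every nonzero null vector $y$ there is an $i$ with
\begin{equation}\label{avoid}
|\alpha(h_iy)\alpha'(h_iy)|\ge e^{-5\kappa}\|h_iy\|^2.
\end{equation}
Let $\rho$ be the norm of the restriction of $\alpha\otimes\alpha'$ to $W$. Extend that restriction to a functional $\theta$ of norm $\rho$ on $V\otimes V$. The form $\alpha\otimes\alpha'-\theta$ vanishes on $W$, so it is the sum of a skew form and a multiple $cq$ of $q$. Therefore
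\[\alpha(z)\alpha'(z')+\alpha(z')\alpha'(z)=2c\,q(z,z')+\theta(z,z')+\theta(z',z).\]
Taking $z\neq0$ in $\ker\alpha\cap\ker\alpha'$ and using (\ref{form}) gives $|c|\,\|q\|\le2^\iota e^{2\kappa}\rho$. Taking $z=z'$ of norm one then gives $|\alpha(z)\alpha'(z)|\le4^\iota e^{2\kappa}\rho$.

On the other hand, some $z$ of norm one has $|\alpha(z)\alpha'(z)|\ge2^{-\iota}$. To see this, take unit vectors $z_1,z_2$ at which $\alpha,\alpha'$ attain their norms. At an archimedean place, adjust their phases and bisect the angle between them. At a finite place, one of $z_1$, $z_2$, $z_1+z_2$ works.

Hence $\rho\ge8^{-\iota}e^{-2\kappa}\ge e^{-3\kappa}$. Since $y\otimes y\in W$, inequality (\ref{rankone}) gives an $i$ with $|\alpha(h_iy)\alpha'(h_iy)|\ge e^{-4\kappa}\|y\|^2$. As $\|h_i\|^2\le e^\kappa$ on $V$, this proves (\ref{avoid}).

\smallskip\noindent\emph{Step 3: long words have bounded norm.}
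Let $k=\lfloor1/(8D\epsilon)\rfloor$, so that $k\ge D$. Suppose that $u\in S^{2k}$ has an eigenvalue $\mu$ with $|\mu|_v>e^{5\kappa}$. Then $\mu^{-1}$ is also an eigenvalue. Choose $\alpha,\alpha'$ of norm one with $\alpha\circ u=\mu\alpha$ and $\alpha'\circ u=\mu^{-1}\alpha'$. Fix a nonzero null vector $y$, and let
\[E=\{\gamma\in\Lambda:|\alpha(\gamma y)\alpha'(\gamma y)|\ge e^{-5\kappa}\|\gamma y\|^2\}.\]
By (\ref{avoid}) the sets $h_i^{-1}E$ cover $\Lambda$, so (\ref{quasi}) gives $\nu(E)\ge e^{-D\epsilon}/D$. For $\gamma\in u^jE$, the ratio $|\alpha(\gamma y)/\alpha'(\gamma y)|$ lies between $|\mu|^{2j}e^{-5\kappa}$ and $|\mu|^{2j}e^{5\kappa}$. So the sets $u^jE$ with $0\le j<3D$ are disjoint. Each has measure at least $e^{-\epsilon(6Dk+D)}/D\ge1/(eD)$. This is impossible, because $3>e$.

Thus all eigenvalues of elements of $S^{2k}$ are at most $e^{5\kappa}$ in absolute value. For $w\in S^k$ we have $wh_i\in S^{2k}$, and (\ref{cramer}) gives
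\begin{equation}\label{words}
\|w\|\le e^{7\kappa}=e^{kt},\qquad\text{where }t=7\kappa/k.
\end{equation}

\smallskip\noindent\emph{Step 4: a better frame.}
We use the standard construction of an adapted norm from the theory of the joint spectral radius. If $v$ is finite, put
\[\|y\|'=\max_{0\le j<k}\ \max_{w\in S^j}e^{-jt}\|wy\|.\]
By (\ref{words}), $\|sy\|'\le e^t\|y\|'$ for $s\in S$. Every ultrametric norm on $\Cv^N$ is within a factor arbitrarily close to $1$ of the norm of a frame. Hence $\beta_v\le t$.

If $v$ is archimedean, put $\Phi(X)=|S|^{-1}\sum_ss^*Xs$ and $X=\sum_{0\le j<k}e^{-2jt}\Phi^j(1)$. By (\ref{words}), $\Phi(X)\le e^{2t}X$ as Hermitian forms. Pass to a frame that is orthonormal for $X$. Taking traces, the mean of $\|s\|_2^2$ over $S$ is at most $Ne^{2t}$. If $s$ has singular values $\sigma_i$, then
\[\|s\|_2^2+\|s^{-1}\|_2^2-2N=\sum_i(\sigma_i-\sigma_i^{-1})^2\ge4\sinh^2\ell_v(s).\]
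Since $S=S^{-1}$, summing over $S$ gives $\sinh^2\ell_v(s)\le\frac12N|S|(e^{2t}-1)\le N^5te^{2t}$. As $\sinh(t+c)\ge ce^t$ for $c\ge0$, it follows that $\beta_v\le t+\sqrt{N^5t}$.

\smallskip\noindent\emph{Step 5: summing over the places.}
Let the initial frame vary so that $b$ tends to $\beta_v$. The bounds of Step 4 then hold with
\[t=t_v=\tfrac7k\bigl(20D^2(\beta_v+\iota_v)-\log|\Delta|_v\bigr)\ge0.\]
Write $\cH=\cH(S)$ and $\tau=\int t_v$. By the product formula, $\tau=140D^2(\cH+2)/k\le N^{13}\epsilon(\cH+2)$. By the Cauchy--Schwarz inequality,
\[\cH\le\tau+\sqrt{N^5\tau}\le2N^9\sqrt\epsilon\,(\cH+2).\]
Since $2N^9\sqrt\epsilon\le\frac12$, we get $\cH\le8N^9\sqrt\epsilon\le N^{10}\sqrt\epsilon$. Now let $\epsilon$ decrease to $\omega(S)$.
\end{proof}

\section{The Height Gap}\label{gap}

Throughout this section $S$ is admissible and $\Lambda=\langle S\rangle$. The first proposition already suffices for manifolds.

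\begin{prop}\label{torsion}
Let $g\in\Lambda$. Suppose that some system of frames has $\int b_v\le N^{-8}$ and $\int\ell_v(g)\le N^{-8}$. Then $g$ has finite order.
\end{prop}

\begin{proof}
Suppose not. Being diagonalizable, $g$ has an eigenvalue $\lambda$ that is not a root of unity. Let $E$ be the set of eigenvalues whose ratio to $\lambda$ is a root of unity, and let $P$ be its spectral projection. As $\lambda^{-1}\notin E$, we have $P\ne0,1$.

There is an $h\in S^{N^2}$ such that $P'=hPh^{-1}$ does not commute with $P$. Otherwise, by Lemma~\ref{escape} and Zariski density, all $\G$--conjugates of $P$ would commute with each other. The connected group $\G$ would then preserve each of their joint eigenspaces, contrary to irreducibility. Since $S^{N^2}$ spans $\End V$, there is an $h'\in S^{N^2}$ with $\tr((PP'-P'P)h')\ne0$. Let $\theta$ be a nonzero eigenvalue of $(PP'-P'P)h'$.

Let $\mu$ range over the ratios of an eigenvalue in $E$ to one outside $E$. There are at most $N^2$ such ratios. None is a root of unity, and each has $\hgt(\mu)\le2N^{-8}$. Put $\delta_v=\min(1,\min_\mu|\mu-1|_v)$ and $T=N^4$. By Lemma~\ref{vander}(a),
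\begin{equation}\label{gaps}
\int_\infty\log^+\frac1{T\delta_v}+\int_f\log\frac1{\delta_v}\le N^2\Bigl(2N^{-4}+\frac{\log T}{T-1}\Bigr)\le\frac{C\log N}{N^2}.
\end{equation}
At a finite place, Lemma~\ref{proj}(a) gives
\[\log|\theta|_v\le4N\ell_v(g)+2N\log(1/\delta_v)+3N^2b_v.\]

At an archimedean place, put $\phi=N^5\ell_v(g)+\log^+(1/(T\delta_v))$ and $a=\exp(N\phi+2N^2b_v)$. By Lemma~\ref{proj}(b) and the polar decomposition of $h$, each of $P$ and $P'$ is within $a-1$ of an orthogonal projection. Two orthogonal projections $\Pi,\Pi'$ have a commutator of norm at most $\frac12$, because $2\Pi-1$ and $2\Pi'-1$ are unitary. So
\[\|PP'-P'P\|\le\tfrac12+2(a^2-1)\le\tfrac12a^8,\]
and therefore $\log|\theta|_v\le-\log2+8N\phi+17N^2b_v$.

Sum over all places. The product formula and (\ref{gaps}) give
\[\log2\le8N^{-2}+17N^{-6}+\frac{C\log N}N,\]
which is false for $N\ge N_0$.
\end{proof}

It remains to deal with torsion. Let $\cP$ be the set of the first $\lceil16\log N\rceil$ primes, and put
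\[L=N^{3\sum_{p\in\cP}p},\qquad I=2\lfloor\log_2N\rfloor+2,\qquad\eta=N^{-24I^2-9}L^{-1}.\]
Chebyshev's estimate gives $\sum_{p\in\cP}p\le C(\log N)^2\log\log N$. Hence
\begin{equation}\label{eta}
\log(1/\eta)\le C(\log N)^3\log\log N\le C(\log N)^4.
\end{equation}

The next lemma allows us to take arbitrarily high powers, a limited number of times, without leaving the elements of finite order.

\begin{lemma}\label{chain}
Suppose that $\cH(S)<\eta$.
\begin{enumerate}
\item[(a)] Every element of $S$ has finite order, and $\Lambda$ preserves a lattice in $K_v^N$ for every finite place $v$.
\item[(b)] Let $g_0\in S$. For $1\le i\le I$, let $w_i=g_{i-1}h_ig_{i-1}h_i^{-1}$ with $h_i\in S^L$, and let $g_i$ be any power of $w_i$. Then every $w_i$ has finite order.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a system of frames with $\int b_v<\eta$. Since $2N\eta\le N^{-8}$, Proposition~\ref{torsion} shows that all elements of $S^{2N}$ have finite order. We now use Shirshov's theorem \cite[\S4.2]{Row}: if a finitely generated algebra over a commutative ring satisfies a monic polynomial identity of degree $d$, and all words of length at most $d$ in the generators are integral, then the algebra is a finitely generated module. Matrices of size $N$ satisfy the standard identity of degree $2N$. So $S$ generates a module-finite algebra over the valuation ring of $K_v$, and (a) follows.

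At the finite places, replace the frames by bases of invariant lattices. Then $\ell_v$ vanishes on $\Lambda$ for finite $v$, and still $\int b_v<\eta$.

We prove (b) by induction on $i$. Suppose that $w_j$ has finite order for $j<i$. At an archimedean place, let $\delta$ be the minimum of $1$ and the numbers $|\lambda/\lambda'-1|_v$, where $\lambda\neq\lambda'$ are eigenvalues of one of these $w_j$. Put $y_j=\max(\ell_v(g_j),Lb_v)$, so that $y_0=Lb_v$ and $\ell_v(w_j)\le4y_{j-1}$. Put $A=8N^3$. Lemma~\ref{proj}(c), with the parameters $1/\delta$ and $1$, gives for $0<j<i$
\[y_j\le Ay_{j-1}/\delta\qquad\text{and}\qquad y_j\le A\bigl(y_{j-1}+\log(1/\delta)\bigr).\]
Let $T=N^{10I}$. Where $\delta\ge T^{-2}$, iterate the first inequality. Elsewhere iterate the second, and note that $\log(1/\delta)\le2\log^+(1/(T\delta))$. In both cases
\[y_{i-1}\le(AT^2)^ILb_v+2IA^I\log^+\frac1{T\delta}.\]
At most $IN^2$ roots of unity enter the definition of $\delta$. By Lemma~\ref{vander}(b),
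\[\int_\infty y_{i-1}\le N^{24I^2}L\eta+2I^2N^{4I+2}\frac{\log T}{T-1}\le2N^{-9}.\]
So $\int\ell_v(w_i)\le8N^{-9}\le N^{-8}$, and $w_i$ has finite order by Proposition~\ref{torsion}.
\end{proof}

Zariski density lets us force many primes into the order of an element.

\begin{lemma}\label{primes}
Let $1\ne g\in\Lambda$. There is an $h\in S^L$ such that $w=ghgh^{-1}$ either has infinite order or has order divisible by every $p\in\cP$.
\end{lemma}

\begin{proof}
For $p\in\cP$, choose an automorphism $\sigma_p$ of $\Qbar$ that raises each root of unity of order prime to $p$ to its $p$th power. If $w$ has finite order prime to $p$, then $\tr(w^p)=\sigma_p(\tr w)$. So it suffices to find $h\in S^L$ at which
\[F(h)=\prod_{p\in\cP}\bigl(\tr(w^p)-\sigma_p(\tr w)\bigr)\]
is nonzero. The factor indexed by $p$ is a matrix coefficient of $\Lambda$ acting by conjugation on the sum of $(\End V)^{\otimes p}$ and the $\sigma_p$--twist of $\End V$. So $F$ is a matrix coefficient in dimension $\prod_p(N^{2p}+N^2)\le L$. By Lemma~\ref{escape}, we need only show that $F$ does not vanish on all of $\Lambda$.

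Let $\mathbf H$ be the identity component of the Zariski closure of $\{(h,(\sigma_ph)_p):h\in\Lambda\}$ in $\G\times\G^{\cP}$. It maps onto every factor. It is an irreducible variety, so it is enough to show, for each $p$, that
\[f(h,h')=\tr\bigl((ghgh^{-1})^p\bigr)-\tr(g'h'g'h'^{-1}),\qquad g'=\sigma_pg,\]
is not identically zero on the image of $\mathbf H$ in the corresponding product $\G\times\G$. Since $\mathfrak g$ is simple, the Lie algebra of this image is $\mathfrak g\oplus\mathfrak g$ or the graph of an automorphism. In either case the image contains $\{(h,XhX^{-1}):h\in\G\}$ for some $X\in O(q)$.

Choose real algebraic null vectors $\xi,\xi'$ with $q(\xi,\xi')=1$, spanning lines that $g$ does not preserve. Distinct real null lines are never orthogonal, so $q(g\xi,\xi)$ and $q(g\xi',\xi')$ are nonzero. Let $a(t)\in\G$ multiply $\xi$ by $t$ and $\xi'$ by $t^{-1}$, and fix their orthogonal complement. Then $ga(t)ga(t)^{-1}$ is a Laurent polynomial in $t$ of degree two. Its leading coefficient is the map $y\mapsto q(y,\xi)\,q(g\xi',\xi')\,g\xi$, which has rank one and nonzero trace. So the first term of $f(a(t),Xa(t)X^{-1})$ has degree exactly $2p$. The second has degree at most two, and hence $f\not\equiv0$.
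\end{proof}

An element of finite order is uniquely the product of two of its powers, its \emph{$p$--part} and its \emph{$p'$--part}, whose orders are a power of $p$ and prime to $p$. A permutation whose order has many prime factors has a nontrivial power with small support. This idea goes back to Jordan; see Babai and Seress \cite{BS}. The following is a linear analogue.

\begin{lemma}\label{halve}
Suppose that $\Lambda$ preserves a lattice at every finite place. Let $w\in\Lambda$ have finite order and $\rank(w-1)\le2m$, where $m$ is a positive integer. Then there is a $p\in\cP$ for which the $p$--part $z$ of $w$ has the following property. Whenever $h\in\Lambda$ and $y=zhzh^{-1}$ has finite order, the $p'$--part $y'$ of $y$ satisfies $\rank(y'-1)\le m/2$.
\end{lemma}

\begin{proof}
For a prime $p$, sort the $N$ eigenvalues of $w$ into classes according to their $p'$--parts. In each class choose an eigenvalue of largest multiplicity. Let $j_p$ count, with multiplicity, the eigenvalues that differ from the chosen one in their class.

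If the eigenvalue $1$ occurs more than $2m$ times, discard all but $2m$ copies of it. It still has the largest multiplicity in its class, so no $j_p$ changes. The remaining multiset has size $M\le\min(4m,N)$. Let $\zeta$ be a uniformly random member of it, with $p$--part $\zeta_p$ and $p'$--part $\zeta_{p'}$. The variable $\zeta_{p'}$ determines the parts of $\zeta$ at all other primes. So the chain rule for Shannon entropy gives Han's inequality
\[\sum_{p\in\cP}H(\zeta_p\mid\zeta_{p'})\le H(\zeta)\le\log N.\]
On a class of size $s$ with largest multiplicity $s'$, the conditional entropy is at least $\log(s/s')\ge1-s'/s$. Thus $H(\zeta_p\mid\zeta_{p'})\ge j_p/M$, and $\sum_{p\in\cP}j_p\le4m\log N$. Fix $p\in\cP$ with $j_p\le m/4$.

Enlarge $K$ to contain the eigenvalues of $w$ and $y$. Take an invariant lattice at a place above $p$, and denote reduction modulo the maximal ideal by a bar. The $p'$--part of $w$ has order invertible in the valuation ring, so the lattice is the direct sum of its eigenlattices. Subtract from $z$, on each eigenlattice, the $p$--part of the eigenvalue chosen in that class. The resulting map has rank $j_p$. Roots of unity of $p$--power order reduce to $1$, so $\rank(\bar z-1)\le j_p$. Consequently $\rank(\bar y-1)\le2j_p$, and at most $2j_p$ eigenvalues of $y$ fail to reduce to $1$. A root of unity that reduces to $1$ has $p$--power order. Therefore $\rank(y'-1)\le2j_p\le m/2$.
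\end{proof}

\begin{theorem}\label{heightgap}
Every admissible set $S$ has $\cH(S)\ge\exp(-C(\log N)^4)$. If $\Lambda$ is torsion free, then $\cH(S)\ge N^{-8}$.
\end{theorem}

\begin{proof}
For the second assertion, apply Proposition~\ref{torsion} to a nontrivial element of $S$. For the first, by (\ref{eta}) it is enough to rule out $\cH(S)<\eta$.

Assume that $\cH(S)<\eta$, and choose $1\ne g_0\in S$. We build a sequence as in Lemma~\ref{chain}(b), so every $w_i$ has finite order. Suppose that $g_i\ne1$ has been constructed, where $i\le I-2$ is even, and let $m=\rank(g_i-1)$.

By Lemma~\ref{primes}, we can choose $h_{i+1}\in S^L$ so that the order of $w_{i+1}$ is divisible by every prime in $\cP$. As $w_{i+1}$ is a product of two conjugates of $g_i$, we have $\rank(w_{i+1}-1)\le2m$. Let $p$ be the prime given by Lemma~\ref{halve}, and let $g_{i+1}\ne1$ be the $p$--part of $w_{i+1}$. By Lemma~\ref{primes} again, choose $h_{i+2}\in S^L$ so that the order of $w_{i+2}$ is divisible by every prime in $\cP$. Let $g_{i+2}$ be the $p'$--part of $w_{i+2}$. Then $g_{i+2}\ne1$, and Lemma~\ref{halve} gives $\rank(g_{i+2}-1)\le m/2$.

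At the end we have $g_I\ne1$ and $\rank(g_I-1)\le2^{-I/2}N<1$, a contradiction.
\end{proof}

\section{Volumes of Hyperbolic Orbifolds}\label{volumes}

Proposition~\ref{slow} and Theorem~\ref{heightgap} combine to bound growth from below.

\begin{corollary}\label{rate}
Every admissible set $S$ has $\omega(S)\ge\exp(-C(\log N)^4)$. If $\langle S\rangle$ is torsion free, then $\omega(S)\ge N^{-36}$.
\end{corollary}

\begin{proof}[Proof of Theorem~\ref{margulis}]
Suppose that $r\le r_0$ is not a Margulis number of $\Gamma$. By Proposition~\ref{reduce} and Corollary~\ref{rate},
\[3nr\ge\exp\bigl(-C(\log(n+1))^4\bigr),\]
and $3nr\ge(n+1)^{-36}$ if $\Gamma$ is torsion free. After $C$ is enlarged, the numbers in the theorem are at most $r_0$ and violate these inequalities, for every $n\ge2$.
\end{proof}

We can now prove the main result.

\medskip\noindent\textbf{Theorem~\ref{main}.} \emph{For $n\ge2$, every hyperbolic $n$--orbifold $Q$ satisfies $\Vol[Q]\ge\exp(-Cn(\log n)^4)$. If $Q$ is a manifold, or is not compact, then $\Vol[Q]\ge n^{-Cn}$.}

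\begin{proof}
We may assume that $Q=\HH^n/\Gamma$ has finite volume. The positive lower bounds of \cite{AW} cover the finitely many $n<70$, at the cost of enlarging $C$. Let $n\ge70$. If $Q$ is not compact, apply Proposition~\ref{cusp}. If $Q$ is compact, Theorem~\ref{margulis} provides the Margulis number $r=\exp(-C(\log n)^4)$, or $r=n^{-C}$ for a manifold. We may take $r\le1/100$. Proposition~\ref{count} then gives $\Vol[Q]\ge r^nn^{-Cn}$, which is of the required form in both cases.
\end{proof}

By (\ref{eta}), the factor $(\log n)^4$ in Theorems~\ref{main} and~\ref{margulis} can be replaced by $(\log n)^3\log\log n$ for $n\ge3$.

\section{Comparison of Bounds}\label{compare}

\subsection{General Orbifolds}
For $n\ge4$, the bounds of \cite{AW} and \cite{AWW} are obtained by dividing the volume of a ball of radius $0.114$, in a sphere of dimension $n(n+1)/2$, by $\Vol[SO(n)]$. The logarithm of the numerator is at most $-(\frac12-o(1))n^2\log n$. That of the denominator is $-(\frac14+o(1))n^2\log n$. So Theorem~\ref{main} exceeds both bounds for all large $n$, by a factor of at least $\exp((\frac14-o(1))n^2\log n)$.

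\subsection{Manifolds}
The embedded ball found by Martin \cite{Mar} and by Friedland and Hersonsky \cite{FH} has radius exponentially small in $n$, as is the Margulis constant of Kellerhals \cite{Kel04}. The resulting volume bounds have the form $\exp(-cn^2)$. Bounds of the shape $n^{-Cn}$ were already available in even dimensions, from the Gauss--Bonnet formula, and for cusped manifolds \cite{Kel98}. The second assertion of Theorem~\ref{main} is therefore new for closed manifolds of odd dimension. An example of M.~Kapovich \cite[\S5]{Bel}, of infinite covolume, shows that a Margulis number valid for all discrete groups cannot exceed $C/\sqrt n$.

\subsection{Arithmetic Orbifolds}
The minimal volume of an arithmetic hyperbolic $n$--orbifold was determined by Belolipetsky and by Belolipetsky and Emery; see \cite[\S3]{Bel}. It grows super-exponentially with $n$, and it is conjectured to be the minimum over all orbifolds. The bound of Theorem~\ref{main} still tends to zero, so it remains far from that conjecture.

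\begin{thebibliography}{99}

\bibitem{AWW} I. Adeboye, M. Wang and G. Wei, \emph{On the volume of orbifold quotients of symmetric spaces}, arXiv:1808.05747.

\bibitem{AW} I. Adeboye and G. Wei, \emph{On volumes of hyperbolic orbifolds}, Algebr. Geom. Topol. 12 (2012), 215--233.

\bibitem{BS} L. Babai and \'A. Seress, \emph{On the degree of transitivity of permutation groups: a short proof}, J. Combin. Theory Ser. A 45 (1987).

\bibitem{Bel} M. Belolipetsky, \emph{Hyperbolic orbifolds of small volume}, Proceedings of the ICM, Seoul, 2014; arXiv:1402.5394.

\bibitem{BoS} A. Borel and J.-P. Serre, \emph{Th\'eor\`emes de finitude en cohomologie galoisienne}, Comment. Math. Helv. 39 (1964).

\bibitem{Br} E. Breuillard, \emph{A height gap theorem for finite subsets of $GL_d(\Qbar)$ and nonamenable subgroups}, Ann. of Math. 174 (2011); arXiv:0804.1391.

\bibitem{Br2} E. Breuillard, \emph{A strong Tits alternative}, arXiv:0804.1395.

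\bibitem{CHL} L. Chen, S. Hurtado and H. Lee, \emph{A height gap in $GL_d(\Qbar)$ and almost laws}, Groups Geom. Dyn. 19 (2025), 899--912.

\bibitem{CG} S. S. Chen and L. Greenberg, \emph{Hyperbolic spaces}, in Contributions to Analysis, Academic Press, 1974, 49--87.

\bibitem{Col} M. J. Collins, \emph{On Jordan's theorem for complex linear groups}, J. Group Theory 10 (2007).

\bibitem{EMO} A. Eskin, S. Mozes and H. Oh, \emph{On uniform exponential growth for linear groups}, Invent. Math. 160 (2005).

\bibitem{FHR} M. Fr\k{a}czyk, S. Hurtado and J. Raimbault, \emph{Topological complexity of arithmetic locally symmetric spaces}, arXiv:2202.13899.

\bibitem{FH} S. Friedland and S. Hersonsky, \emph{Jorgensen's inequality for discrete groups in normed algebras}, Duke Math. J. 69 (1993).

\bibitem{Fur} H. Furstenberg, \emph{A note on Borel's density theorem}, Proc. Amer. Math. Soc. 55 (1976).

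\bibitem{GL} R. M. Guralnick and M. Lorenz, \emph{Orders of finite groups of matrices}, arXiv:math/0511191.

\bibitem{Her} S. Hersonsky, \emph{Covolume estimates for discrete groups of hyperbolic isometries having parabolic elements}, Michigan Math. J. 40 (1993).

\bibitem{KM} D. A. Kazhdan and G. A. Margulis, \emph{A proof of Selberg's hypothesis}, Mat. Sb. 75 (1968).

\bibitem{Kel98} R. Kellerhals, \emph{Volumes of cusped hyperbolic manifolds}, Topology 37 (1998).

\bibitem{Kel04} R. Kellerhals, \emph{On the structure of hyperbolic manifolds}, Israel J. Math. 143 (2004).

\bibitem{Mar} G. J. Martin, \emph{Balls in hyperbolic manifolds}, J. London Math. Soc. 40 (1989).

\bibitem{Rag} M. S. Raghunathan, \emph{Discrete Subgroups of Lie Groups}, Springer, 1972.

\bibitem{Row} L. H. Rowen, \emph{Polynomial Identities in Ring Theory}, Academic Press, 1980.

\bibitem{Wang} H. C. Wang, \emph{Discrete nilpotent subgroups of Lie groups}, J. Differential Geom. 3 (1969).

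\bibitem{Wat} P. L. Waterman, \emph{M\"obius transformations in several dimensions}, Adv. Math. 101 (1993).

\end{thebibliography}

\end{document}
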